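# Singular supports on arithmetic schemes are equidimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimensions of all components of the singular support of a constructible étale sheaf on a regular arithmetic scheme. No condition is imposed on the singularities of the sheaf in characteristic zero.

Beilinson [B] proved that a constructible sheaf on a smooth variety $X$ has a singular support, all of whose components have dimension $\dim X$. Saito [S2] extended the definition to regular schemes of mixed characteristic and constructed a relative variant [S3]. Ooe and Takeuchi [OT] proved that the singular support exists in that setting and has dimension at most $n=\dim X$. In this article we prove the other half of Beilinson's theorem, the lower bound, in its exact form.

Saito's cotangent bundle lives on the special fibre only. A horizontal component of dimension $n$ should therefore leave on it a trace of dimension $n-1$. We construct this trace from the singular support of the generic fibre. We show that it has pure dimension $n-1$, that it lies in the singular support, and that all other components have dimension $n$. For a regular scheme over $\mathbb Z$, the singular support is then a finite union of cones of dimension $n$, some horizontal and some vertical.

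The reduction by the Veronese embedding and the Radon transform is Beilinson's, and so is the idea of using Zariski–Nagata purity. The Legendre transform in mixed characteristic is taken from [OT]. The main work is an analogue of the Deligne–Laumon theory [L] in which $p$ is the coordinate on a curve. The curve is a disc of Fargues and Fontaine [FF], and we compute its cohomology by tilting.

## 1. Main results

**1.1.** *Conventions and notation.* Let $\mathcal O$ be a complete discrete valuation ring with fraction field $K$ of characteristic $0$ and algebraically closed residue field $k$ of characteristic $p$. An *arithmetic scheme of dimension $n$* is a regular separated flat $\mathcal O$-scheme $X$ of finite type with $X_K$ of pure dimension $n-1$. Since $\mathcal O$ is finite over $W=W(k)$, we take $\mathcal O=W$ in the proofs.

Fix a finite field $\Lambda$ of characteristic $\ell\ne p$. A *sheaf* is a bounded constructible complex of $\Lambda$-modules. It is *lisse* if its cohomology sheaves are locally constant. Functors are derived. The rank $\operatorname{rk}$, the Euler characteristic $\chi$ and the Swan conductor $\operatorname{Sw}$ of a complex are alternating sums.

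For $X$ regular of finite type over $\mathcal O$, we write $T^*X$ for the Frobenius–Witt cotangent bundle of [S2], restricted to the reduced special fibre. Its fibre at a closed point $x$ is the Frobenius twist of $\mathfrak m_x/\mathfrak m_x^2$. We identify the underlying sets and write $df(x)$ for the class of $f\in\mathfrak m_x$. If $X$ is smooth over $W$, then $dp$ spans a line subbundle $\langle dp\rangle$, and the quotient is the Frobenius twist of $T^*X_k$. A *cone* is a closed conical subset.

**1.2.** Let $h:U\to X$ be a separated morphism of finite type with $U$ regular. It is *$C$-transversal*, for a cone $C\subset T^*X$, if $dh$ kills no nonzero covector of $C$. It is *$\mathcal F$-transversal* if the *defect*
$$\delta_h(\mathcal F)=\operatorname{Cone}(h^*\mathcal F\otimes h^!\Lambda\to h^!\mathcal F)$$
vanishes. A sheaf $\mathcal F$ is *micro-supported* on $C$ if the base of $C$ contains $X_k\cap\operatorname{supp}\mathcal F$ and every $C$-transversal $h$ is $\mathcal F$-transversal near $U_k$. We use the following result.

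**Theorem** ([OT], Theorems A and B). *For a sheaf $\mathcal F$ on an arithmetic scheme of dimension $n$, there is a smallest cone $SS(\mathcal F)$ on which $\mathcal F$ is micro-supported. One has $\dim SS(\mathcal F)\le n$.*

We also have Beilinson's cone $SS(\mathcal F_K)\subset T^*X_K$. As $K$ has characteristic $0$, it is a finite union of conormal cones $T^*_YX_K$.

**1.3.** *Specialization of covectors.* Let $x\in X(\mathcal O_{\bar K})$ have reduction $\bar x$, and let $\lambda$ be a covector of $X_K$ at $x$. Both are defined over a finite extension $K'/K$. Choose a smooth $X'\to X$ and an immersion $c:\operatorname{Spec}\mathcal O_{K'}\to X'$ lifting $x$; one can take $X'=\mathbb A^1_X$. The conormal module $N$ of $c$ is free, and
$$N\otimes K'=T^*_cX'_K,\qquad N\otimes k\subset T^*_{\bar c}X'.$$
Let $\operatorname{sp}\lambda$ be the image of $N\cap K'\lambda$ in $N\otimes k$. It lies in $T^*_{\bar x}X$ and is independent of the choices (see 3.1). It is a line if $\lambda\ne0$.

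For a cone $L\subset T^*X_K$, let $\operatorname{sp}L$ be the union of the $\operatorname{sp}\lambda$ over all such $(x,\lambda)$ in $L$.

**1.4.** Here is our main result.

**Theorem.** *Let $\mathcal F$ be any sheaf on an arithmetic scheme $X$ of dimension $n$.*

*(i) The set $\operatorname{sp}SS(\mathcal F_K)$ is a cone of pure dimension $n-1$.*

*(ii) It is contained in $SS(\mathcal F)$.*

*(iii) Every irreducible component of $SS(\mathcal F)$ not contained in it has dimension $n$.*

*Thus every component of $SS(\mathcal F)$ has dimension $n$ or $n-1$, and those of dimension $n-1$ are components of $\operatorname{sp}SS(\mathcal F_K)$.*

Parts (i) and (ii) are proved in 3.2 and 3.3, and part (iii) in 5.4.

*Examples.* (i) Let $Z\subset X$ be a connected regular closed subscheme. Then $SS(\Lambda_Z)$ is its conormal bundle along $Z_k$. This has dimension $n-1$ if $Z$ is flat and meets $X_k$, and dimension $n$ if $Z\subset X_k$. So both dimensions occur.

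(ii) If $\mathcal F_K$ is lisse, then every component of $SS(\mathcal F)$ outside the zero section has dimension $n$.

(iii) If $\dim SS(\mathcal F)<n$, then $SS(\mathcal F)=\operatorname{sp}SS(\mathcal F_K)$ is determined by the generic fibre.

*Remark.* For smooth $X$ there is a cruder horizontal cone. Take the closure of $SS(\mathcal F_K)$ in $T^*(X/W)$, and then the preimage of its special fibre in $T^*X$. This cone has dimension $n$ and need not lie in $SS(\mathcal F)$. For the constant sheaf on $\{t=p\}\subset\mathbb A^1_W$ it is a whole cotangent plane, whereas $\operatorname{sp}$ gives the line spanned by $dt-dp$. The theorem describes the components inside the cruder cone as well. This is why horizontal singularities are allowed throughout §4.

**1.5.** Let $X$ be regular, separated, flat and of finite type over $\mathbb Z[1/\ell]$, with $X_{\mathbb Q}$ of pure dimension $n-1$. For each prime $p$ we have the singular support $SS_p(\mathcal F)$ of $\mathcal F$ on $X\otimes\mathbb Z_{(p)}$. It exists by [OT] and can be computed over $W(\bar{\mathbb F}_p)$ (see 2.3). The *total singular support* is the disjoint union of $SS(\mathcal F_{\mathbb Q})$ and all the $SS_p(\mathcal F)$.

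An irreducible conormal cone $L\subset T^*X_{\mathbb Q}$ has a closure $\bar L$, the union of $L$ and its specializations at all primes. By 1.4(i), the fibres of $\bar L$ over the curve $\operatorname{Spec}\mathbb Z[1/\ell]$ have pure dimension $n-1$. We therefore assign to $\bar L$ the dimension $n$.

**Theorem.** *The total singular support is a finite union of irreducible cones of dimension $n$. They are the closures of the components of $SS(\mathcal F_{\mathbb Q})$, together with finitely many cones lying over closed points of $\operatorname{Spec}\mathbb Z[1/\ell]$.*

The proof is in 5.5.

*Questions.* (i) Singular supports exist on all regular schemes satisfying Saito's finiteness condition. Does 1.4 hold in that generality? We do not treat imperfect residue fields, or schemes that are only topologically of finite type.

(ii) Does every irreducible $n$-dimensional cone in $T^*X$ occur in a singular support? Over a field this is Drinfeld's question in [B].

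## 2. Preliminary lemmas

**2.1.** We recall some facts from [OT] (Corollaries 2.7 and 2.8, formula (3.1), Lemma 3.1) and [S2, §1]. The notation $h^\circ C$ and $r_\circ C$ is that of [B, 1.2].

(a) Call a nonzero covector $\eta$ *bad* if $\eta=df(w)$, where $f$ is a function near a closed point $w$ of the special fibre of some $\mathbb A^m_X$, and $V(f)\to X$ is not $\mathcal F$-transversal on any neighbourhood of $w$. Then $SS(\mathcal F)$ is the union of the closure of the bad covectors and the zero section over $X_k\cap\operatorname{supp}\mathcal F$.

(b) The singular support is local on $X$. One has $SS(h^*\mathcal F)\subset h^\circ SS(\mathcal F)$ for $h$ smooth. One has $SS(r_*\mathcal F)\subset r_\circ SS(\mathcal F)$ for $r$ proper, with equality for closed immersions. If $SS(\mathcal F)$ lies in the zero section, then $\mathcal F$ is lisse near $X_k$.

(c) A closed immersion $U\subset X$ is $\mathcal F$-transversal at a geometric point $x$ if and only if $R\Gamma(X_{(x)}\smallsetminus U,\operatorname{Cone}(\mathcal F_x\to\mathcal F))=0$.

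(d) For a composition $hg$ there is a triangle
$$\delta_g(h^*\mathcal F)\otimes g^*h^!\Lambda\to\delta_{hg}(\mathcal F)\to g^!\delta_h(\mathcal F).$$

**2.2.** Consider the following condition on a sheaf $M$ on a regular excellent scheme $X$:
$$H^i_x(M)=0\quad\text{for all geometric points }x\text{ and all }i<\dim\mathcal O_{X,x}.\tag{D}$$
We call $M$ *perverse* if, in addition, $H^i(M_x)=0$ for $i>\dim\mathcal O_{X,x}$. So we normalize the perverse t-structure to make local systems in degree $0$ perverse.

**Lemma.** *(i) Condition (D) is preserved by pullback along morphisms of finite type between regular schemes. For $X$ smooth over $W$, it is also preserved along $W$-morphisms $\operatorname{Spec}W(\kappa)[[u_1,\dots,u_m]]\to X$, where $\kappa\supset k$ is algebraically closed.*

*(ii) If $M$ is perverse and the fibre of $SS(M)$ at $x\in X_k$ has dimension $\le e$, then $M_x$ lies in degrees $\le e$.*

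*(iii) One has $SS(\mathcal F)=\bigcup_jSS({}^pH^j\mathcal F)$.*

*Proof.* We use Gabber's purity, duality and affine Lefschetz theorems [ILO].

(i) Our morphisms are locally composed of regular morphisms and embeddings of regular divisors. For a regular morphism, use regular base change and purity in the fibres. For a divisor $i$ with complement $j$, the functor $j_!$ preserves (D) because $j$ is affine. The triangle $j_!j^*M\to M\to i_*i^*M$ then gives the claim.

(ii) By (i) and duality, an $M$-transversal pullback of $M$ is perverse. By constructibility we can assume that $x$ is closed. Restrict $M$ to a regular subscheme of dimension $e$ through $x$ whose conormal space meets $SS(M)_x$ only in $0$.

(iii) For a regular divisor $i$, the functor $i^*$ has perverse amplitude $[0,1]$, and $i^![2]$ has amplitude $[-1,0]$. So $\delta=\delta_i[2]$ has amplitude $[-1,0]$. If $\delta(\mathcal F)=0$, then $\delta({}^p\tau_{>j}\mathcal F)\simeq\delta({}^p\tau_{\le j}\mathcal F)[1]$. The left side lies in degrees $\ge j$ and the right side in degrees $<j$, so both vanish. Now apply 2.1(a). $\square$

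**2.3. Lemma.** *(i) Let $\operatorname{Spec}W[[u]]\to X$ be a $W$-morphism whose restriction to $u=0$ is $SS(M)$-transversal. Let $z$ be the image of the closed point. Then*
$$R\Gamma(\operatorname{Spec}W[[u]][1/u],\operatorname{Cone}(M_z\to M))=0.$$

*(ii) Singular support commutes with the base change $\mathcal O_0\to\mathcal O$ from an excellent discrete valuation ring with perfect residue field to its completed strict henselization.*

*Proof.* (i) By Popescu's theorem, $W[[u]]$ is a filtered colimit of smooth $W[u]$-algebras $A_\alpha$, which we can assume to map to $X$. The section $u=0$ factors through $\operatorname{Spec}A_\alpha/u$ and $\operatorname{Spec}A_\alpha$. Hence both are $SS(M)$-transversal at the image of the closed point. Apply 2.1(d) and (c), and pass to the limit.

(ii) Bad covectors stay bad, by regular base change. Conversely, write $\mathcal O$ as a colimit of smooth $\mathcal O_0$-algebras $A_\alpha$. A hypersurface as in 2.1(a) descends to the $A_\alpha$. At the image of $w$, its conormal either lies outside $T^*X$ or equals the given covector. If this covector is not in the pullback of $SS(\mathcal F)$, then the descended hypersurfaces are $\mathcal F$-transversal near the images of $w$. So is their limit. $\square$

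## 3. The horizontal part

**3.1.** In the situation of 1.3, the map $N\to c^*\Omega_{X'/X}$ kills $N\cap K'\lambda$, since its target is torsion free. Hence $\operatorname{sp}\lambda\subset T^*_{\bar x}X$.

Enlarging $K'$ and lifting $c$ along a smooth map $X''\to X'$ gives a map of conormal modules that is injective modulo the maximal ideal. So it does not change $\operatorname{sp}\lambda$. Any two choices are dominated by a third. Thus $\operatorname{sp}\lambda$ is well defined and compatible with smooth pullback.

For a closed immersion $i:X\to P$ of arithmetic schemes, one has
$$\operatorname{sp}(i_\circ L)=i_\circ\operatorname{sp}L.\tag{3.1.1}$$
Indeed, the conormal module of $c$ in $\mathbb A^1_P$ surjects onto the one in $\mathbb A^1_X$. Taking the preimage of a saturated submodule commutes with reduction.

**3.2.** *Proof of 1.4(i).* Let $L=T^*_YX_K$ with $Y$ irreducible. The case of a zero section is clear, so assume that $Y$ has positive codimension.

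By de Jong [dJ], there is a projective alteration $Z$ of the closure of $Y$ in $X$, with $Z$ regular. Embed $Z$ in $X'=\mathbb P^m_X$, and let $N_Z$ be its conormal bundle. Over a dense open subset of $Z_K$ that is étale over the smooth locus of $Y$, the pullback of $L$ is a subbundle of $N_Z$. Let $\tilde L$ be its closure in $N_Z$. It is integral and flat over $W$, and $\tilde L_K\to L$ is proper and surjective.

The map $\tilde L\to T^*(X'/X)$ is zero. So the natural map from the special fibre of $N_Z$ to $T^*X'$ induces a proper map
$$\pi:(\tilde L_k)_{\rm red}\to T^*X.$$
A pair $(x,\lambda)$ in $L$ lifts to a point of $Z(\mathcal O_{K'})$ together with a vector of $\tilde L_K$. The map from $N_Z\otimes\mathcal O_{K'}$ to the module $N$ of 1.3 is injective modulo the maximal ideal. So $\operatorname{sp}\lambda$ is the image under $\pi$ of the reduction of $(N_Z\otimes\mathcal O_{K'})\cap K'\lambda$. By flatness, every closed point of $\tilde L_k$ lifts to an $\mathcal O_{\bar K}$-point. Therefore $\operatorname{sp}L=\pi(\tilde L_k)$, and this is a cone.

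To find its dimension we use Witaszek's theorem [Wit, Theorem 1.2]. It says that a line bundle on a scheme proper over an excellent base is relatively semiample, provided it is so in characteristic $0$ and is semiample on each fibre of positive characteristic.

Apply this to $\mathcal O(1)$ on $\Pi=P(\tilde L)$ over $X$. On $\Pi_K$ this bundle is pulled back from $P(T^*X_K)$. On $(\Pi_k)_{\rm red}$ its $p$-th power is pulled back from $P(T^*X)$, and nilpotents do not affect semiampleness in characteristic $p$. We obtain a contraction $\Pi\to\Pi'$ over $X$. The scheme $\Pi'$ is integral and flat, and $\Pi'_K$ is finite and surjective over $P(L)$. So $\Pi'_k$ has pure dimension $n-2$.

The maps $\Pi_k\to\Pi'_k$ and $\Pi_k\to P(\operatorname{sp}L)$ contract the same curves, and the first has connected fibres. Hence the image of $\Pi_k$ in the product of their targets is homeomorphic to $\Pi'_k$, and is finite and surjective over $P(\operatorname{sp}L)$. Thus $P(\operatorname{sp}L)$ has pure dimension $n-2$. Since $\Pi\to Z$ is surjective, $\operatorname{sp}L$ is the cone over it. $\square$

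**3.3.** *Proof of 1.4(ii).* The assertion is clear for zero covectors. A closed point of $\tilde L_k$ lifts to a point of any given dense open subset of $\tilde L_K$. So it suffices to treat $\operatorname{sp}\lambda$ for a nonzero smooth point $\lambda$ of $SS(\mathcal F_K)$.

Take $c$ and $X'=\mathbb A^1_X$ as in 1.3, and let $I$ be the ideal of $c$. Choose $f\in I$ whose class generates $N\cap K'\lambda$. Then $df(\bar c)$ spans $\operatorname{sp}\lambda$. After adding a general element of $I^2$, we can assume that the graph of $df$ meets the singular support on $X'_K$ transversally at $c_K$.

The vanishing cycles $\phi=\phi_f(\mathcal F)_{c_K}$ are then nonzero. This follows from their t-exactness, the Milnor formula and the positivity of the characteristic cycle [S1, 5.9 and 5.14]. Choose $e\ge2$ such that the subgroup $I_e$ of index $e$ in the inertia group $\hat{\mathbb Z}(1)$ acts trivially on the cohomology of $\phi$. Then $R\Gamma(I_e,\phi)\ne0$.

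Put $H=\{f=y^e\}\subset\mathbb A^1_{X'}$ and $H_0=H\cap\{y=0\}$. By 2.1(c), the immersion $H_0\to H$ is not transversal for $\mathcal F|_H$ at $c_K$. By 2.1(d), one of $H\to X$ and $H_0\to X$ is not $\mathcal F$-transversal at $c_K$. Both schemes are regular near $\bar c$, and for both the kernel of the cotangent map at $\bar c$ is $\operatorname{sp}\lambda$. Hence $\operatorname{sp}\lambda\subset SS(\mathcal F)$. $\square$

**3.4.** From now on $\kappa$ denotes an algebraically closed extension of $k$, and $K_\kappa=W(\kappa)[1/p]$. The letter $E$ denotes a complete algebraically closed nonarchimedean field with $\kappa\subset\mathcal O_E$, and $\varpi$ is a pseudo-uniformizer.

Let $X=\mathbb A^N_W$ and $s\in X(W(\kappa))$. The cotangent map $ds$ is a linear form on the fibre of $T^*X$ at $s\bmod p$, with value $1$ on $dp$. We call $s$ *$C$-transversal* if $ds$ kills no nonzero point of $C$. We write $s_K$ for the corresponding $K_\kappa$-point.

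Let $\tau\in X(W(\mathcal O_E))$ be congruent to $s$ modulo $[\varpi]$. Let $\xi=[c]-p$ with $0\ne c\in\mathfrak m_E$. Then $W(\mathcal O_E)/\xi=\mathcal O_{E^\sharp}$ for an algebraically closed field $E^\sharp$ of characteristic $0$. The $\xi$-adic completion of $W(\mathcal O_E)[1/p]$ is isomorphic to $E^\sharp[[\xi]]$ as a $K_\kappa$-algebra. So $\tau$ gives a formal arc $\gamma$ in $X_{E^\sharp}$.

**Lemma.** *Let $L$ be a finite union of conormal cones, and suppose that $s$ is $\operatorname{sp}L$-transversal. Then $\lambda(\gamma'(0))\ne0$ for every nonzero $\lambda\in L_{\gamma(0)}$. In particular, $L$ has no nonzero covector at $s_K$.*

*Proof.* Use the notation of 3.2. After scaling, $\lambda$ lifts to an $\mathcal O_{E^\sharp}$-point $\nu$ of $\tilde L$ with nonzero reduction $\bar\nu$. Lift the underlying point of $Z$ to a point $\tau'\in X'(W(\mathcal O_E))$ over $\tau$. The ideal of $Z$ pulls back into $(\xi)$, so we get a linear map
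$$N_Z\otimes\mathcal O_{E^\sharp}\to(\xi)/(\xi^2).$$
After inverting $p$, it sends $\nu$ to $\lambda(\gamma'(0))\xi$, by Taylor's formula.

The map $W(\mathcal O_E)\to W(\mathcal O_E/\mathfrak m_E)$ sends $\xi$ to $-p$ and $\tau$ to $s$. So the reduction of the image of $\nu$ is $ds(\pi\bar\nu)$, up to sign and Frobenius twist. This is nonzero by assumption. For the last assertion take $\tau=s$, so that $\gamma$ is constant. $\square$

## 4. Sheaves on discs with coordinate $p$

Here is the plan. To a deformation $\tau$ of a section $s$ we attach a complex $\phi(\tau)$ of vanishing cycles, namely the reduced cohomology of a disc. We compute its Euler characteristic in 4.2. In 4.3 we show that a nonzero class of degree one stays nonzero on nearby discs. So if $H^1\phi$ has constant dimension in a family, it is a local system. On a punctured plane this local system is constant by Zariski–Nagata purity, and then condition (D) forces it to vanish (4.6).

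**4.1.** Let $S=\operatorname{Spa}(R,R^+)$ be affinoid perfectoid over $\kappa$. Let $\epsilon$ be a pseudo-uniformizer, and let $\xi=[c]-p$ with $c$ topologically nilpotent. Put
$$D_S(\xi,\epsilon)=\{|\xi|\le|[\epsilon]|\ne0\}\subset\operatorname{Spa}W(R^+).$$
For $c=0$ we write $Y_S(\epsilon)$. The ring of functions is $B=B_0[1/[\epsilon]]$, where $B_0$ is the $[\epsilon]$-adic completion of $W(R^+)[\xi/[\epsilon]]$. We pull sheaves on $\operatorname{Spec}B$ back to the étale site of the disc.

The diamond of the disc is a quasi-compact open subset of $S\times_\kappa\operatorname{Spd}W(\kappa)$ [FS, II.1]. So it has a projection $g$ to $S$. The functor $g_*$ commutes with base change, and cohomology takes cofiltered limits of such spaces to colimits [Sch, 17.6 and 14.9]. Our sheaves are overconvergent, hence so are their direct images. So it suffices to consider points of $S$ of rank one.

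Over $S=\operatorname{Spa}E$, a nonzero function has finitely many zeros. They are *classical points*, that is, points of the form $[c']-p=0$ with $c'\in\mathfrak m_E$. We use two towers.

* Let $K_\infty$ be an infinite abelian $p$-adic Lie extension of a finite extension of $K_\kappa$. Its completion tilts to the completed perfection of its field of norms $\kappa((x))$ [Win]. So $Y_E(\epsilon)\otimes\mathcal O_{K_\infty}$ has the diamond of an ordinary closed disc over $E$ with coordinate $x$. Here $|x|$ is a power of $|p|$.
* Fix $d\ge1$ and adjoin to $D_E(\xi,\epsilon)$ the roots $\xi^{1/dp^j}$ for all $j$. A point of the limit is a topologically nilpotent $x$ together with the untilt defined by $p-[c]+[x]^d$. So the limit is the diamond of the ordinary disc $|x|^d\le|\epsilon|$.

A finite flat cover of $p$-power degree induces a split injection on cohomology, by the trace map. The towers therefore give the following facts.

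(a) The cover $D_E(\xi,\epsilon)[\xi^{1/d}]$ is acyclic. Its boundary circle has one-dimensional $H^0$ and $H^1$, the latter spanned by the Kummer class, and no other cohomology.

(b) The complement of finitely many classical points in a disc is connected.

(c) An annulus $\rho_1\le|p|\le\rho_2$, extended to a finite extension of $K_\kappa$, is connected. It has the same cohomology as each of its boundary circles.

**4.2.** Let $Y=Y_E(\epsilon)$ and let $M$ be a sheaf on $\operatorname{Spec}B$. Assume that on some annulus $\rho\le|p|\le|\epsilon|$, with $\rho<|\epsilon|$, its cohomology sheaves are pulled back from Galois modules over $K_\kappa$. Let $V_{\rm out}$ be the alternating sum of these modules. Let $V_{\rm in}$ be the pullback of $M$ to $W(E)[1/p]$, and let $M_0$ be the stalk at $p=0$.

**Theorem.** *The cohomology of $M$ on $Y$ is finite, and*
$$\chi(Y,M)=\chi(M_0)+\operatorname{Sw}V_{\rm out}-\operatorname{Sw}V_{\rm in}-\sum_y(\operatorname{rk}M-\chi(M_y)),$$
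*where $y$ runs over the classical points of characteristic $0$. If $M$ lies in degree $0$, then $H^i(Y,M)=0$ for $i\ge2$.*

*Proof.* By dévissage we can assume that $M=j_!G$, where $G$ is a local system on the complement of $p=0$ and of classical points $y_1,\dots,y_e$. Let $\xi_i=[c_i]-p$ be an equation of $y_i$.

(a) *Removing the points $y_i$.* Choose small disjoint discs $D_i$ around the $y_i$. The residue field at $y_i$ is algebraically closed of characteristic $0$. So on $D_i\smallsetminus y_i$ the sheaf $G$ is given by a representation of the Kummer group $\mu_b$ of some root $\xi_i^{1/b}$.

The simple representations of $\mu_b$ are summands of $\Lambda[\mu_d]$ with $d$ prime to $\ell$. By 4.1(a), $M$ has no cohomology on $D_i$, and has Euler characteristic $0$ on the boundary circle of $D_i$. Let $U$ be the affinoid obtained from $Y$ by removing the interiors of the $D_i$. By Mayer–Vietoris, it suffices to prove finiteness on $U$, and then $\chi(Y,M)=\chi(U,M)$.

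(b) *Tilting.* The Lubin–Tate tower of $\mathbb Q_{p^2}$ gives a totally ramified extension of $K_\kappa$ with group $\Gamma=\mathbb Z_p^2$. For a closed procyclic subgroup $H\subset\Gamma$, possibly trivial, let $K_H$ be its fixed field. The preimage $U_H$ of $U$ in the corresponding tower is an affinoid in the ordinary disc over $E$. For a Galois module $V$, write $\operatorname{Sw}^HV$ for its Swan conductor over the field of norms of this tower.

The pullback of $G$ to $U_H$ is meromorphic at $x=0$. To see this, let $\mathcal R$ be the ring of power-bounded functions on the perfectoid cover of a small disc around $p=0$. It is $p$-adically complete, and $\mathcal R[1/p]$ is perfectoid for the $p$-adic topology, with tilt $\mathcal R^\flat[1/x]$. So a finite étale $\mathcal R[1/p]$-algebra trivializing $G$ tilts to a finite étale $\mathcal R^\flat[1/x]$-algebra. Tilting commutes with base change, so the local monodromy at $x=0$ is the tilt of $V_{\rm in}$.

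We now use Huber's formula [H2, §10]. For a local system $G$ on a smooth affinoid curve $V$ over $E$, it reads
$$\chi(V,G)=\operatorname{rk}G\cdot\chi(V,\Lambda)-\sum_v\operatorname{sw}_vG.$$
Here $v$ runs over the finitely many boundary points of rank two. The number $\operatorname{sw}_v$ is defined as usual from the function $\sigma\mapsto\operatorname{ord}_v(\sigma t/t-1)$ on the local Galois group, where $t$ is a parameter upstairs.

Apply this to $U_H$ minus a small open disc around $x=0$. Removing that disc does not change the Euler characteristic of $M$, since $G$ is meromorphic. By the definition of $\operatorname{sw}_v$, the conductor at the new boundary point is $\operatorname{Sw}^HV_{\rm in}$. At the outer boundary point it is $-\operatorname{Sw}^HV_{\rm out}$. The other boundary points lie over the $D_i$. Thus
$$\chi(U_H,M)=c_H\operatorname{rk}G+\operatorname{Sw}^HV_{\rm out}-\operatorname{Sw}^HV_{\rm in}+\sum_i\beta_{i,H}(G),\tag{4.2.1}$$
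where $c_H$ does not depend on $G$. Each $\beta_{i,H}$ is an additive function of the representation of $\mu_b$ at $y_i$. It vanishes on the trivial representation. It is invariant under $\operatorname{Aut}\mu_b$, because the ramification filtration consists of subgroups.

(c) *Descent.* The cohomology of $U_{\{1\}}$ is a finite $\Gamma$-module. Its $H$-invariants are the cohomology of $U_H$, and its $\Gamma$-invariants are the cohomology of $U$. This proves finiteness. Let $m(\psi)$ be the alternating multiplicity of a character $\psi:\Gamma\to\bar\Lambda^\times$. Then
$$\chi(U_H,M)=\sum_{\psi|_H=1}m(\psi),\qquad\chi(U,M)=m(1).$$

For a Galois module $V$, put $d(\psi)=\operatorname{Sw}(V\otimes\psi)-\operatorname{rk}V\cdot\operatorname{Sw}\psi$. This vanishes when the slope of $\psi$ exceeds those of $V$, hence for all but finitely many $\psi$. By [Win, §3.3], $\operatorname{Sw}^HV$ is the Swan conductor of $V$ over any sufficiently large finite subextension of $K_H$. The induction formula gives
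$$\operatorname{Sw}^HV=\sum_{\psi|_H=1}d(\psi),\qquad\operatorname{Sw}V=d(1).$$

Consider any finite set of characters. Artin's induction theorem, applied to a finite quotient of $\Gamma$, gives finitely many rational numbers $a_H$ with the following property: for $\psi$ in that set, $\sum_{H\subset\ker\psi}a_H$ equals $1$ if $\psi=1$ and $0$ otherwise. Taking this combination of the identities (4.2.1), we get
$$\chi(Y,j_!G)=c\operatorname{rk}G+\operatorname{Sw}V_{\rm out}-\operatorname{Sw}V_{\rm in}+\sum_i\beta_i(G).\tag{4.2.2}$$
One choice of the $a_H$ serves for any finite list of local systems and radii $\epsilon$. The functions $\beta_i$ do not depend on $\epsilon$. Taking $G=\Lambda$ gives $c=-e$.

(d) *The functions $\beta_i$ vanish.* By invariance under $\operatorname{Aut}\mu_b$, it suffices to check this on $\Lambda[\mu_d]$ for $d\mid b$ prime to $\ell$. Let $G$ be the direct image of $\Lambda$ from the cover $z^d=\xi_i$. Work on a disc so large that this cover is isomorphic to $z^d=-p$ near the boundary.

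Write $d=d'p^v$ with $d'$ prime to $p$. The cover is acyclic by 4.1(a). It has $d'$ points over $p=0$, one point over $y_i$, and $d$ points over each other $y_j$. So
$$\chi(Y,j_!G)=-de+d-d'.$$
The different of $z^d=-p$ gives $\operatorname{Sw}V_{\rm out}=dv$. Over $W(E)$ the cover splits into $d'$ covers of the form $z^{p^v}=1+p\cdot(\text{unit})$. Each is Eisenstein in $z-1$ and has discriminant exponent $vp^v$. So $\operatorname{Sw}V_{\rm in}=dv-d+d'$. Substituting in (4.2.2) gives $\beta_i(G)=0$. This proves the formula.

(e) *Vanishing.* We can pass to the ordinary disc of the first tower, viewed as a Berkovich space. There the cohomology is $H^i_c(V,G)$, where $V$ is the complement of a compact set of classical points. It vanishes for $i>2$.

Let $V_0$ be the part of $V$ in the open disc. Let $A$ be a thin half-open annulus containing the boundary circle, and put $A_0=A\cap V_0$. By 4.1(c), $H^2_c(A,G)=0$. As $V_0$ is connected, Poincaré duality [Be] shows that $H^2_c(A_0,G)\to H^2_c(V_0,G)$ is surjective. Mayer–Vietoris gives $H^2_c(V,G)=0$. $\square$

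**4.3.** Let $S$ be strictly totally disconnected. Its rank one points form the profinite set $\pi_0(S)$. Let $t_i$ be points of this set converging to $t$ along an ultrafilter. The words "almost all $i$" refer to this ultrafilter. Put $D=D_S(\xi,\epsilon)$ and $D'=D_S(\xi,\epsilon\delta)$, where $\delta$ is a pseudo-uniformizer.

Suppose that $\operatorname{Spec}B$ maps to a regular excellent flat $W$-scheme $Z$ of dimension $\le2$. All sheaves on $Z$ in this subsection are assumed to be lisse at the image of the generic point of $\operatorname{Spec}B_t$.

**Lemma.** *Let $M$ be a sheaf on $Z$ satisfying (D). If a class in $H^1(D,M)$ vanishes on $D_{t_i}$ for almost all $i$, then it vanishes on $D'_t$.*

*Proof.* A class on $D_t$ extends uniquely to a germ of a neighbourhood of $t$. So we have maps to ultraproducts
$$\alpha^q(M):H^q(D_t,M)\to\prod\nolimits_{\rm ultra}H^q(D_{t_i},M).$$
On both sides we pass to the colimit over radii that decrease to the radius of $D'$. This allows us to shrink the disc slightly at each step. The $\alpha^q$ form a morphism of cohomological functors. We must show that $\alpha^1(M)$ is injective.

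(a) *Limits of functions.* Over a field $E$, put $\|f\|=\inf\{|a|:f\in[a]B_0\}$, with $|\epsilon|=1/2$. This norm is multiplicative, because $B_0/[\mathfrak m_E]B_0$ is a polynomial ring over the residue field.

Let $E^*$ be the metric ultraproduct of the residue fields $E_i$ of the $t_i$. It is an algebraically closed extension of the residue field of $t$. Modulo $[\delta]^a$, restriction to the smaller disc factors through
$$W(\mathcal O_{E_i})[\Theta]/([\epsilon]\Theta-\xi,\ \Theta^a,\ [\delta]^a).$$
This is a finitely presented module, so its formation commutes with products over $i$. Letting $a$ grow, we get a ring homomorphism $\lim$ from bounded families $f_i\in B_{t_i}$ to functions on the smaller disc over $E^*$. The same holds with $\delta$ replaced by any of its $p$-power roots.

For $f\in B$, the limit of its restrictions is its restriction over $t$. In particular, if $f$ is nonzero over $t$, then the $\|f\|_{t_i}$ are bounded below for almost all $i$.

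(b) *If $\nu:Z'\to Z$ is finite flat and étale at the generic point of the fibre, then $\alpha^0(\nu_*\Lambda)$ is bijective and $\alpha^1(\nu_*\Lambda)$ is injective.*

Let $\mathcal A$ be the corresponding finite projective $B$-algebra. Some $d\in B$ that is nonzero over $t$ kills the cokernel of the trace form $\mathcal A\to\mathcal A^\vee$. Let $e_i\in\mathcal A_{t_i}$ be idempotents. For $a\in\mathcal A$, the trace $\operatorname{Tr}(e_ia)$ is a sum of eigenvalues of $a$, so it is bounded in $i$. Hence the $de_i$ are bounded. By (a), so are the $e_i$.

Their limit is an idempotent. By base change for $H^0$, it comes from an idempotent $e$ defined near $t$. The traces $\operatorname{Tr}(e_i-e)^2$ are integers between $0$ and the rank of $\mathcal A$, with limit $0$. So $e_i=e$ for almost all $i$. Traces also show that a nonzero idempotent stays nonzero. This proves the first claim.

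A class in $H^1$ is a finite étale $\Lambda$-torsor over $\mathcal A$. A trivialization of it is an idempotent whose translates are orthogonal and have sum $1$. The same argument, applied to the algebra of the torsor, shows that trivializations pass to the limit.

(c) *If $Q$ lies in degree $0$ and has no local sections supported in codimension $2$, then $\alpha^0(Q)$ is injective.*

Let $q$ be a section that is nonzero over $t$ and zero over almost all $t_i$. By 4.1(b), it is nonzero at some classical point $y$. Small discs centred at $y$, over small neighbourhoods of $t$, are cofinal among the étale neighbourhoods of $y$. On one of them, $q$ comes from a connected étale $Z$-scheme $Z_1$. We can assume that its support contains a divisor $V(h)$ through the image of $y$.

Then $h$ is a unit on the small disc over almost all $t_i$. So $\|h\|_{t_i}$ is the absolute value of $h$ at the centre, and this tends to $0$. By (a), $h$ vanishes identically over $t$. Hence the support of $q$ contains a point at which $Q$ is lisse, and so it is all of $Z_1$. This is a contradiction.

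(d) *If $G$ lies in degree $0$ and satisfies (D), then $\alpha^0(G)$ is bijective and $\alpha^1(G)$ is injective.*

Let $\nu$ be the normalization of $Z$ in a cover trivializing $G$ on its lisse locus. It is flat, since $\dim Z\le2$. By (D) there is an exact sequence $0\to G\to\nu_*\Lambda^r\to Q\to0$ with $Q$ as in (c). The claim follows from (b) and (c) by a diagram chase.

(e) Let $c\in\ker\alpha^1(M)$, and let $y$ be a classical point over $t$. On a small disc around $y$, the class $c$ comes from an étale $Z$-scheme, where it defines a triangle $M\to M_1\to\Lambda$. The sheaf $\mathcal H^0M_1$ satisfies (D). The section $1$ of $\Lambda$ lifts to it over almost all $t_i$. By (d), it lifts over $t$. So $c$ vanishes near $y$.

By 4.1(b), the image of $c$ in $H^0(D_t,\mathcal H^1M)$ is therefore zero. So $c\in H^1(D_t,\mathcal H^0M)$. On every fibre $H^1(\mathcal H^0M)$ injects into $H^1(M)$. Hence $c=0$ by (d). $\square$

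**4.4.** *Vanishing cycles.* Let $M$ be a perverse sheaf on $X=\mathbb A^N_W$. Let $s\in X(W(\kappa))$ be such that $M$ is lisse at $s_K$, and put $z=s\bmod p$. On the completed local scheme of $X_{W(\kappa)}$ at $z$, put
$$M'=\operatorname{Cone}(M_z\to M).$$
By (D), a nonzero section of $\mathcal H^0M$ on this scheme vanishes nowhere. So $M'$ lies in degrees $\ge0$. By purity, $M'$ satisfies (D). The same holds after each local pullback as in 2.2(i).

Let $\tau\in X(W(\mathcal O_E))$ be congruent to $s$ modulo $[\varpi]$. Define
$$\phi(\tau)=R\Gamma(Y_E(\varpi^{1/r}),\tau^*M'),\qquad r\gg0.$$
On a small polydisc around $s_K$, the cohomology sheaves of $M'$ are pulled back from $K_\kappa$. For large $r$, the map $\tau$ sends an outer annulus into this polydisc. So $\phi(\tau)$ is independent of $r$ by 4.1(c), and 4.2 applies to $\tau^*M$ with $V_{\rm out}=M_{s_K}$.

Now let $A=W(\kappa)[[u_1,\dots,u_m]]$ with $m\ge1$, and let $\sigma:\operatorname{Spec}A\to X$ satisfy $\sigma(0)=s$. Let $T$ be the analytic locus of $\operatorname{Spa}\kappa[[u^{1/p^\infty}]]$. It is a quasi-compact perfectoid space. We have a family of discs
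$$g:Y_T=\{|p|^r\le\max|[u_i]|\}\to T.$$
Here $r$ is chosen so that the cohomology sheaves of $\sigma^*M'$ come from $K_\kappa$ on a polydisc slightly larger than $P=\{\max|u_i|\le|p|^r\}$. Pull $M'$ back along $\sigma([u])$, and put $\Phi=g_*M'$. The stalks of $\Phi$ are the complexes $\phi(\sigma([u(t)]))$. Put $A_j=W(\kappa)[[u^{1/p^j}]]$.

**Lemma.** *One has*
$$R\Gamma(T,\Phi)=\varinjlim_jR\Gamma(\operatorname{Spec}A_j\smallsetminus V(u),M').$$
*The term $j=0$ is a direct summand, and the cohomology vanishes in degrees $<m$.*

*Proof.* The diamond $Y_T$ is the limit of the subsets $Y_j=\{|p|^r\le\max|u_i|\}$ of the analytic loci of $\operatorname{Spa}A_j$. So it suffices to compare $Y_j$ with $\operatorname{Spec}A_j\smallsetminus V(u)$. We do this for $j=0$; the other cases are the same.

The analytic locus is $Y_0\cup P$. It has the same cohomology as the punctured spectrum of $A$ [H1, 3.5.13]. The fibre of restriction to $Y_0$ is the fibre of $R\Gamma(P,M')\to R\Gamma(P\cap Y_0,M')$. The fibre of restriction to $\operatorname{Spec}A\smallsetminus V(u)$ is the local cohomology at the centre of $P$. Geometrically, $P\cap Y_0$ has the cohomology of $\mathbb A^m\smallsetminus0$. So the natural map identifies both fibres with $R\Gamma(K_\kappa,M'_{s_K})(-m)[-2m]$, where the twist is applied to the coefficients. This proves the formula. The trace gives the splitting.

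Since $M'_z=0$, the $j$-th term has $H^q$ equal to $H^{q+1}_{V(u)}(M')$. By (D), local cohomology at the closed point starts in degree $m+1$. By purity, at the generic point of $V(u)$ it starts in degree $2m\ge m+1$. $\square$

**4.5. Lemma.** *One has $H^0\phi(\tau)=0$ for every $\tau$.*

*Proof.* Every $\tau$ is a fibre of the family $s+[\varpi]\sum_jp^j[y_j]$. Its base is the perfectoid polydisc over $\kappa((\varpi))$ with infinitely many coordinates $y_j=(y_{1j},\dots,y_{Nj})$. Sections of $\mathcal H^0M'$ have open and closed support. So a nonzero section on one fibre spreads to nonzero sections on all geometric fibres over a nonempty open subset.

This open subset contains one defined by conditions on finitely many $y_j$. We can choose these coordinates in a finite extension $\kappa[[u]]$ of $\kappa[[\varpi]]$, and choose the others freely. The ring $W(\kappa[[u]]^{\rm perf})$ is the $p$-adic completion of $\bigcup_jA_j$. Hence, after replacing $u$ by a $p$-power root, we can assume that $\tau=\sigma([u])$ as in 4.4, with $m=1$.

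A section is determined by its restriction to an outer annulus. There it is a $\operatorname{Gal}(\bar K_\kappa/K_\kappa)$-invariant vector of the stalk at $s_K$. So it is fixed by the Galois group of $\kappa((u))$, and it lies in $H^0(T,\Phi)$. This group is zero by 4.4. $\square$

**4.6. Proposition.** *In the situation of 4.4, one has $\mathcal H^1\Phi=0$ in each of the following cases.*

*(i) $m=1$, $\kappa=k$, and $s$ is $SS(M)$-transversal.*

*(ii) $m=2$, and all stalks of $\mathcal H^1\Phi$ have the same dimension.*

*Proof.* (i) A class in the geometric stalk is defined over the completed perfection $F$ of a finite extension $k((v))$ of $k((u))$. We have $[u]=[v]^e\cdot(\text{unit})$. Approximate this unit modulo $p^i$ by a unit of some $W[[v^{1/p^{j}}]]$, with $v$ standing for $[v]$. We get elements $u_i$ converging to $u_\infty=[u]$.

The points $\sigma(u_i)$ form a family over $(\mathbb N\cup\infty)\times\operatorname{Spa}F$. Our class spreads to a neighbourhood of $\infty$. For finite $i$, the cohomology of the disc over $F$ vanishes, by 4.4 and 2.3(i). Now extend scalars from $F$ to its completed algebraic closure, and apply 4.3 with $Z=\operatorname{Spec}W[[u]]$. The class is zero.

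(ii) Pull $\mathcal H^1\Phi$ back to a strictly totally disconnected cover $S$ of $T$. It becomes a sheaf on $\pi_0(S)$ with finite stalks of constant dimension. The discs map to the punctured spectrum of $A$, which is regular of dimension $2$. By 4.3, a basis of one stalk stays linearly independent nearby. So the pullback is locally constant, and by descent $\mathcal H^1\Phi$ is a local system on $T$.

Finite étale covers of $T$ come from the punctured spectrum of $\kappa[[u_1,u_2]]$, by formal GAGA on the blow-up of the closed point. They are trivial by Zariski–Nagata purity. So $\mathcal H^1\Phi$ is constant. By 4.5, its global sections are $H^1(T,\Phi)$. This group is zero by 4.4. $\square$

## 5. The vertical part

**5.1.** Let $X=\mathbb A^N_W$. Let $J\simeq\mathbb A^{2N}_k$ be the affine bundle of linear forms on $T^*X$ with value $1$ on $dp$. We call its points *jets*. The jet $d\tau$ of $\tau\in X(W(\kappa))$ is given by the first two Witt coordinates of $\tau$. For a cone $C$, let $J(C)\subset J$ be the closed set of jets that kill a nonzero covector of $C$.

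The next result is the local form of 1.4(iii).

**Proposition.** *Let $M$ be a perverse sheaf on $X$. Put $\Sigma=SS(M)$ and $L=SS(M_K)$. Let $J^\circ\subset J$ be a nonempty open subset such that:*

*(a) $J^\circ$ does not meet $J(\operatorname{sp}L)$;*

*(b) $J^\circ\cap J(\Sigma)$ has codimension $\ge2$;*

*(c) the fibres of $\Sigma$ over the image of $J^\circ$ have dimension $\le2$.*

*Then $J^\circ$ does not meet $J(\Sigma)$.*

The proof is in 5.3. In 5.2 and 5.3, all sections of $X$ are assumed to have their jets in $J^\circ$.

**5.2.** *The conductor of a section.* Let $h$ be a rational function on $X_K$ whose order along each prime divisor, with generic point $\zeta$, is $\operatorname{rk}M-\chi(M_\zeta)$. For $\tau\in X(W(\kappa))$, the sheaf $M$ is lisse at $\tau_K$ by 3.4. Put
$$a(\tau)=\chi(M_{\tau\bmod p})-\operatorname{Sw}M_{\tau_K}+v_p(h(\tau)).$$
This integer does not change when $\kappa$ is enlarged. By Krasner's lemma, it is locally constant for the $p$-adic topology on $X(W(\kappa))$.

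Let $\tau\in X(W(\mathcal O_E))$ be congruent to $s$ modulo $[\varpi]$. We can view $\tau$ as a point of $X(W(E))$, whose jet is a generization of the jet of $s$. Put $z=s\bmod p$.

**Lemma.** *(i) One has $\chi(\phi(\tau))=a(\tau)-a(s)$.*

*(ii) Suppose that the stalk of $M$ at $\tau\bmod p$ lies in degrees $\le1$. This holds if $\tau$ is $\Sigma$-transversal. Then $\phi(\tau)$ is concentrated in degree $1$, and $H^1\phi(\tau)$ surjects onto $H^2(M_z)$.*

*Proof.* Let $y$ be a classical point of characteristic $0$. By 3.4, the arc defined by $\tau$ at $y$ is $L$-transversal. Approximate it by a polynomial arc. The pullback of $M$ to this curve is perverse near the origin, so $M_y$ lies in degrees $\le1$. The pullback formula for characteristic cycles [S1, 7.6] gives
$$\operatorname{rk}M-\chi(M_y)=\operatorname{ord}_yh(\tau).$$

By the factorization of primitive elements of $W(\mathcal O_E)$ [FF, 2.4.1], applied to the numerator and the denominator of $h$, we have
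$$\sum_y\operatorname{ord}_yh(\tau)=v_p(h(s))-v_p(h(\tau)).$$
Now (i) follows from 4.2.

Under the hypothesis of (ii), the sheaf $\tau^*M$ lies in degrees $0$ and $1$, and its $\mathcal H^1$ is supported at finitely many classical points. By 4.2, its cohomology lies in degrees $\le1$. By (c) and 2.2(ii), $M_z$ lies in degrees $\le2$. The assertion follows from the definition of $\phi(\tau)$ and from 4.5.

Finally, if $\tau$ is $\Sigma$-transversal, then the fibre of $\Sigma$ at $\tau\bmod p$ has dimension $\le1$. So the hypothesis holds by 2.2(ii). $\square$

**5.3.** *Proof of Proposition 5.1.*

(i) *The function $a$ has the same value $a_0$ on all $\Sigma$-transversal sections.* By local constancy it suffices to consider sections $\sum_{j<m}p^j[y_j]$ with $m\ge2$. For these, $a$ depends only on the scheme point $y\in\mathbb A^{mN}_k$. The points in question form an irreducible open set. So it suffices to show that $a(y)=a(y_0)$ whenever $y_0$ is a closed point of this set lying in the closure of $y$.

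Choose an arc $y(u)$ over $k[[u]]$ with $y(0)=y_0$ and with generic point mapping to $y$. Such an arc exists: pass to a smooth alteration of the closure of $y$, and take algebraically independent power series as local coordinates.

Let $s$ be the section given by $y_0$. After replacing $u$ by a $p$-power root, approximate $\sum p^j[y_j(u)]$ $p$-adically by $\tau=\sigma([u])$, with $\sigma$ as in 4.4 and $\sigma(0)=s$. For a close enough approximation, $a(\tau)=a(y)$. By 5.2(ii) and 4.6(i), $\phi(\tau)=0$. So $a(y)=a(y_0)$ by 5.2(i).

(ii) *For every section $s\in X(W(\kappa))$, one has $a(s)=a_0$ and $H^2(M_z)=0$.* Consider the family
$$\sigma=s+u_1\alpha+u_2\beta,\qquad\alpha,\beta\in W(\kappa)^N.$$
For $(u_1,u_2)\ne0$, the map sending $(\alpha,\beta)\bmod p^2$ to the jet of $\sigma([u])$ is surjective with equidimensional fibres. By (b) and a dimension count, we can choose $\alpha$ and $\beta$ so that only finitely many points of the plane have their jet in the closure of $J^\circ\cap J(\Sigma)$.

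A point of $T$ lies over a proper generization of the origin of this plane. So the corresponding section has its jet in $J^\circ\smallsetminus J(\Sigma)$. By (i) and 5.2, every stalk of $\mathcal H^1\Phi$ has dimension $a(s)-a_0$. By 4.6(ii), this dimension is zero. Then $H^2(M_z)=0$ by 5.2(ii).

(iii) It follows from (ii) and 5.2 that $\phi(\tau)=0$ for all $s$ and all $\tau$. By 4.4 and 2.1(c) we obtain the following statement:

$(*)$ Let $H\to X$ be a morphism with $H$ smooth over $W$. Let $s$ be a $W$-point of $H$ whose image in $X$ has its jet in $J^\circ$. Then $s$ is transversal for $M|_H$ at its closed point.

(iv) The nonzero covectors killed by some jet in $J^\circ$ form an open subset of $T^*X\smallsetminus\langle dp\rangle$. By 2.1(a), it suffices to show that none of them is bad.

Let $\eta=df(w)$ be one of them, and put $H=V(f)\subset\mathbb A^m_X$. As $\eta\notin\langle dp\rangle$, the scheme $H$ is smooth over $W$ near $w$. A jet killing $\eta$ extends to a linear form on $T^*_wH$. So there is a section $s$ of $H$ through $w$ as in $(*)$. The existence of such a section is an open condition on $w$. Shrinking $H$, we can assume that one passes through every closed point of $H_k$.

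Let $\delta$ be the defect of $H\to X$. Suppose that $H_K\to X_K$ fails to be $L$-transversal at a point specializing to $w'\in H_k$. Then $df(w')\in\operatorname{sp}L$, and this covector is killed by the section through $w'$. This contradicts (a). So, by [S1, 8.13], we can shrink $H$ until $\delta$ is supported on $H_k$.

Apply $(*)$ to $H$ and to $X$. By 2.1(d), $s^!\delta=0$. Hence the costalks of $\delta$ at all closed points of $H_k$ vanish. By duality, $\delta=0$. $\square$

**5.4.** *Proof of 1.4(iii).* Suppose that a component of $SS(\mathcal F)$ lies in the zero section. By 2.1(b), $\mathcal F$ is lisse and nonzero near its generic point, so the component lies in $\operatorname{sp}SS(\mathcal F_K)$. In view of 1.2, it remains to rule out a closed point
$$0\ne\eta_0\in SS(\mathcal F)\smallsetminus\operatorname{sp}SS(\mathcal F_K)\quad\text{with}\quad\dim_{\eta_0}SS(\mathcal F)<\dim X.\tag{5.4.1}$$
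By 2.1(b), (3.1.1) and [B, 2.5], these conditions pass to any lift of $\eta_0$ under a closed immersion. They are also local. So we can assume that $X=\mathbb P^d_W$ with $d\ge1$. Put $C=SS(\mathcal F)$, and let $x_0$ be the base point of $\eta_0$.

(i) *Choice of a cubic.* Let $V_0$ be the affine space of cubic forms $\bar g$ over $k$ that vanish at $x_0$ and whose differential there is the image of $\eta_0$ in $T^*X_k$. For $x\ne x_0$, the map sending $\bar g\in V_0$ to its first order jet at $x$ is surjective [B, 4.4].

Consider the pairs $(\eta,\bar g)$ where $\eta$ is a point of $C$, twisted by $\mathcal O(3)$, over some $x\ne x_0$, and where $\bar g(x)=0$ and $d\bar g(x)\equiv\eta\bmod dp$. They form a set of dimension at most
$$\dim C+\dim V_0-(d+1).$$
By 1.2, this is at most $\dim V_0$. So a general $\bar g\in V_0$ occurs in only finitely many pairs. Fix such a nonzero $\bar g$. Lift it to a cubic $g$ over $W$ with $dg(x_0)=\eta_0$.

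Let $i:X\to\mathbb P=\mathbb P^N_W$ be the cubic Veronese embedding. Viewed as a linear form, $g$ gives a covector $\eta_1=dg(x_0)\in T^*\mathbb P\smallsetminus\langle dp\rangle$. It satisfies (5.4.1) for $i_*\mathcal F$.

(ii) *The Radon transform.* Let $Q\subset\mathbb P\times_W\mathbb P^\vee$ be the incidence scheme, with projections $q$ and $q^\vee$. Put $\mathcal G=q^\vee_*q^*i_*\mathcal F$.

Inside $T^*Q$, the pullbacks of $T^*\mathbb P$ and $T^*\mathbb P^\vee$ meet in a subbundle of rank two containing $dp$. Away from $\langle dp\rangle$, this subbundle maps properly and bijectively to each of the two cotangent bundles. We obtain the Legendre homeomorphism
$$T^*\mathbb P\smallsetminus\langle dp\rangle\simeq T^*\mathbb P^\vee\smallsetminus\langle dp\rangle.$$

It matches $SS(i_*\mathcal F)$ with $SS(\mathcal G)$. One inclusion follows from 2.1(b). The other follows from Radon inversion, whose error terms come from $\operatorname{Spec}W$ and are therefore micro-supported on $\langle dp\rangle$. It also matches the specializations of the generic singular supports. This follows from [B, 3.3] and from the compatibility of $\operatorname{sp}$ with the smooth maps $q$ and $q^\vee$.

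Let $\eta\in T^*_z\mathbb P^\vee$ correspond to $\eta_1$; here $z$ is the point $\bar g$. Then $\eta$ satisfies (5.4.1) for $\mathcal G$. By (i), the fibre $SS(\mathcal G)_z$ lies in the union of finitely many lines and the plane spanned by $\eta$ and $dp$.

(iii) *Conclusion.* By 2.2(iii), $\eta\in SS(M)$ for some perverse cohomology sheaf $M$ of $\mathcal G$. We have $SS(M)\subset SS(\mathcal G)$ and $SS(M_K)\subset SS(\mathcal G_K)$. Work in an affine chart around $z$.

Let $v$ be a general jet at $z$ that kills $\eta$. The only covectors of $SS(M)_z$ killed by $v$ are the multiples of $\eta$. Choose a conical open neighbourhood of $\eta$ that avoids $\operatorname{sp}SS(M_K)$ and in which $SS(M)$ has dimension $\le N$. As $P(SS(M))$ is proper over the base, $v$ has a neighbourhood $J^\circ$ whose jets kill no nonzero covector of $SS(M)$ outside that conical neighbourhood.

Then 5.1(a) holds, by 1.4(ii). Each nonzero covector is killed by at most an $(N-1)$-dimensional space of jets. So $J^\circ\cap J(SS(M))$ has dimension at most $2N-2$, which is 5.1(b). After shrinking $J^\circ$, condition 5.1(c) holds by semicontinuity. But $v\in J(SS(M))$, which contradicts 5.1. $\square$

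**5.5.** *Proof of Theorem 1.5.* By 1.4 and 2.3(ii), it suffices to show that $\dim SS_p(\mathcal F)\le n-1$ for all but finitely many $p$.

A representation of a finite group over $\Lambda$ is a summand of one induced from an $\ell$-Sylow subgroup. The latter is an iterated extension of permutation representations. So, by resolution of singularities and induction on the support, $\mathcal F_{\mathbb Q}$ lies in the thick subcategory generated by finitely many sheaves $r_*\Lambda$, with $r:Z\to X_{\mathbb Q}$ proper and $Z$ smooth. After inverting finitely many primes, this holds over the integers, with $X$ and all the $Z$ smooth.

By 2.1(b), it suffices to bound the dimension of $r_\circ(0)$ at $p$, where $0$ is the zero section of $T^*Z$. Since $Z$ is smooth, this cone meets $\langle dp\rangle$ only in the zero section. So it is finite over its image modulo $dp$. That image is, up to Frobenius twist, the fibre at $p$ of the analogous cone in $T^*(X/\mathbb Z)$.

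The generic fibre of the latter cone is isotropic, so it has dimension $\le n-1$. The same bound then holds for all but finitely many of its fibres. $\square$

## References

[B] A. Beilinson, *Constructible sheaves are holonomic*, Selecta Math. 22 (2016).

[Be] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

[FF] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[H1] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.

[H2] R. Huber, *Swan representations associated with rigid analytic curves*, J. reine angew. Math. 537 (2001).

[ILO] L. Illusie, Y. Laszlo, F. Orgogozo, *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).

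[L] G. Laumon, *Semi-continuité du conducteur de Swan (d'après P. Deligne)*, Astérisque 82–83 (1981).

[OT] R. Ooe, D. Takeuchi, *Existence and a dimension bound for singular support in mixed characteristic*, arXiv:2612.46028.

[S1] T. Saito, *The characteristic cycle and the singular support of a constructible sheaf*, Invent. Math. 207 (2017).

[S2] T. Saito, *Cotangent bundle and microsupports in the mixed characteristic case*, Algebra Number Theory 16 (2022).

[S3] T. Saito, *On singular supports in mixed characteristic*, arXiv:2501.07965.

[Sch] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.

[Win] J.-P. Wintenberger, *Le corps des normes de certaines extensions infinies de corps locaux; applications*, Ann. Sci. ÉNS 16 (1983).

[Wit] J. Witaszek, *Relative semiampleness in mixed characteristic*, arXiv:2106.06088.
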